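# Howe's conjecture and homogeneity for $p$-adic reductive symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=G/H$ be a reductive symmetric space over a non-Archimedean local field $k$ of characteristic different from $2$. We prove Howe's finiteness conjecture for $H_k$-invariant distributions on $X_k$ itself, rather than on its tangent space, together with a dual finiteness theorem for spherical characters. When the residue characteristic is large, we prove the analogue of the Hales–Moy–Prasad conjecture: the nilpotent expansion of a spherical character holds on an explicit domain which depends only on the depth. Howe finiteness fails for the triple product space, which is spherical but not symmetric.

## Introduction

Fix a non-Archimedean local field $k$ whose characteristic is not $2$, and write $p$ for its residue characteristic. Let $G$ be a connected reductive $k$-group with a $k$-involution $\sigma$, let $H$ be an open $k$-subgroup of $G^\sigma$, and put $X=G/H$. A subscript $k$ denotes rational points.

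The Cartan decomposition of Delorme–Sécherre [DS] and Benoist–Oh [BO] led to the finiteness of multiplicities and to the Plancherel formula for $X_k$ [De1, De2]. This paper concerns the other half of harmonic analysis on $X_k$: the $H_k$-invariant distributions, which are the local terms of relative trace formulas. They include the orbital integrals and the *spherical characters*. A spherical character of a smooth complex representation $\pi$ is a distribution $f\mapsto\ell(\alpha f)$, where $\alpha:C_c^\infty(X_k)\to\pi$ is a $G_k$-map and $\ell$ is an $H_k$-invariant linear form on $\pi$.

When $G=G'\times G'$ and $\sigma$ exchanges the factors, these are the conjugation-invariant distributions on $G'_k$. Two theorems govern them.

- The first is Howe's finiteness conjecture. It was proved by Clozel [Cl], long after its Lie algebra version, and again by Barbasch–Moy [BM] and He [He].
- The second is the conjecture of Hales, Moy and Prasad on the range of the local character expansion. It was proved for large $p$ by Waldspurger [Wa] in depth zero for many groups, and by DeBacker [DB1] in general.

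For symmetric spaces, the closest earlier results are those of Hakim [Ha] and Rader–Rallis [RR]. Rader and Rallis proved Howe's conjecture on the tangent space, and a nilpotent expansion of spherical characters on an unspecified neighbourhood of the origin. They also showed that some theorems of the group case, such as the density of regular orbital integrals, become false. As far as we know, neither of the two theorems above has been proved for general symmetric spaces. We prove both.

**Theorem 0.1.** *Let $K$ be a compact open subgroup of $G_k$ and $\Omega$ a compact open subset of $X_k$.*

1. *The $H_k$-invariant distributions supported in the closure of $H_k\Omega$ restrict to a finite-dimensional space of linear forms on $C_c^\infty(X_k)^K$.*
2. *The spherical characters of all smooth representations generated by their $K$-fixed vectors restrict to a family of distributions on $H_k\Omega$ with finite-dimensional span.*

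There is no restriction on $p$. We prove the theorem more generally for distributions on one symmetric space of $G$ which are invariant under the group attached to another (Theorem 3.3). It follows from a description by explicit generators of the coinvariants of $C_c^\infty(X_k\times X_k)$, valid over any ring in which $p$ is invertible (Theorem 3.1).

As in [DS], the main tool is the action of involutions on the Bruhat–Tits building $\mathscr B$. Each $x\in X_k$ defines an involution $s_x$ of $\mathscr B$, and each $z\in\mathscr B$ defines compact open subgroups $G_{z,r+}$. The geometric input is the following sharp form of the wave front lemma of [BO] (see Proposition 2.1).

**Proposition 0.2.** *If $z'$ lies on the segment $[z,s_xz]$ and is close enough to $z$, then $G_{z',r+}x=G_{z,r+}x$.*

This lets us slide a test function along the building without changing the values of invariant distributions on it. The idea of decreasing a displacement function comes from [BM], and the resulting grading is a relative form of He's Newton decomposition [He]. In the group case, the compatibility of such truncations with depth goes back to Dat [Da].

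For the second theorem, let $\mathfrak q$ be the $(-1)$-eigenspace of $\sigma$ in the Lie algebra, and let $\mathfrak q_{r+}$ be the union of the Moy–Prasad lattices $\mathfrak q_{z,r+}$ for $z\in\mathscr B^\sigma$. The exponential identifies $\mathfrak q_{0+}$ with a neighbourhood of the origin of $X_k$ (see Theorem 4.3).

**Theorem 0.3.** *Assume that $k$ has characteristic $0$, and that $p$ is large in terms of $\dim G$ and the ramification index of $k$. On the whole of $\mathfrak q_{r+}$, every spherical character of a representation of depth at most $r$ is the Fourier transform of a unique $H_k$-invariant distribution supported on the nilpotent cone of $\mathfrak q$.*

DeBacker's proof in the group case ends by comparing a number of generators with the number of nilpotent orbits. Portilla [Po] parametrized the nilpotent orbits in $\mathfrak q$, but that comparison is not available here, because nilpotent orbital integrals need not extend to invariant distributions (§5.1). We adapt the descent steps of [Wa, DB1] and replace the count by a dilation argument.

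Section 1 collects what we need about filtrations. Section 2 proves Proposition 0.2 and studies pairs of involutions of $\mathscr B$. Theorem 0.1 is proved in §3 and Theorem 0.3 in §4. Section 5 gives two examples, the second of which shows that Theorem 0.1 does not extend to all spherical varieties.

## 1. The Bruhat–Tits building and its filtrations

**1.1.** Let $\mathfrak o$, $\mathfrak p$ and $\varpi$ be the ring of integers of $k$, its maximal ideal and a uniformizer. In §§1–3 we are given two $k$-involutions $\sigma_1,\sigma_2$ of $G$ which generate a finite group of automorphisms of the connected centre. The case of the introduction is $\sigma_1=\sigma_2$.

Let $\mathscr B$ be the extended building of $G$ over $k$. Each group $G_k\rtimes\langle\sigma_i\rangle$ acts on it (see [DS, §1]). The action of $G_k$ is proper, and we fix a compact set $\mathscr C$ with $\mathscr B=G_k\mathscr C$.

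Choose a metric $d$ which is Euclidean on apartments and invariant under $G_k$, $\sigma_1$ and $\sigma_2$. It is CAT(0). In particular, geodesic segments are unique, local geodesics are geodesics, and $z\mapsto d(z,sz)$ is convex for every isometry $s$.

**1.2.** Let $\mathfrak g$ be the Lie algebra of $G_k$. Let $\mathfrak g_{z,t}$, for $z\in\mathscr B$ and $t\in\mathbf R$, be the Moy–Prasad lattices ([MP], [KP, Chapter 13]), normalized so that $\varpi\mathfrak g_{z,t}=\mathfrak g_{z,t+1}$. A subscript $t+$ denotes the union over all $u>t$.

Suppose that $z$ lies in the apartment of a maximal split torus. Then $\mathfrak g_{z,t}$ is the sum of its intersections with the weight spaces of that torus, and the intersection of weight $a$ is a decreasing step function of $t-a(z)$.

We define a number $t_0$ and groups $G_{z,t}$ for $t>t_0$ as follows.

- If $p$ is odd, then $t_0=0$ and the $G_{z,t}$ are the Moy–Prasad subgroups.
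- If $p=2$, then $k$ has characteristic $0$, and we put $G_{z,t}=\exp\mathfrak g_{z,t}$. We take $t_0$ so large that, for $t>t_0$, this is defined, it lies in the pro-unipotent radical of the parahoric subgroup at $z$, and $[\mathfrak g_{z,t},\mathfrak g_{z,t}]\subset4\mathfrak g_{z,t+1}$.

The choice in the second case is possible because the lattices $\mathfrak g_{z,t}$ are finite in number up to conjugation and scaling. The $G_{z,t}$ are then uniform pro-$2$-groups. The exponential preserves indices between such groups, and induces isomorphisms $\mathfrak g_{z,t}/\mathfrak g_{z,t+}\simeq G_{z,t}/G_{z,t+}$.

**1.3.** These families are equivariant under $G_k$, $\sigma_1$ and $\sigma_2$, and have the following properties.

**F1.** The $G_{z,t}$ are open pro-$p$-groups which decrease to $\{1\}$ as $t$ grows. The quotient $G_{z,t}/G_{z,t+}$ is abelian, and $G_{z,t}=G_{z,u+}$ for $u<t$ close to $t$.

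**F2.** If $w$ is close to $z$, then $G_{z,t_0+}$ fixes $w$ and $G_{w,t_0+}$ fixes $z$.

**F3.** If $(w,u)$ is close to $(z,t)$, then $G_{z,t+}\subset G_{w,u+}$ and, when $t>t_0$, $G_{w,u}\subset G_{z,t}$. Only finitely many groups occur when $(z,t)$ stays in a compact set. The same holds for the lattices, for all real $t$.

**F4.** Let $w\in[z,z']$. Then
$$\mathfrak g_{w,t+}=(\mathfrak g_{w,t+}\cap\mathfrak g_{z,t+})+(\mathfrak g_{w,t+}\cap\mathfrak g_{z',t+}),$$
and for odd $p$ we have $G_{w,t+}\subset G_{z,t+}G_{z',t+}$. For all $p$, if $w$ is close to $z$, then $G_{w,t}\subset G_{z,t+}(G_{z,t}\cap G_{z',t})$.

These are read off in an apartment, from the weight decomposition of the lattices and the Iwahori factorization of the groups. For F4, order the roots so that the positive ones are nonnegative on $z'-z$. As $w$ moves from $z$ to $z'$, the positive factors grow, the negative factors shrink, and the factor of weight zero is constant.

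**1.4.** A *character of level $t>t_0$ at $z$* is a complex character $\chi$ of $G_{z,t}/G_{z,t+}$. We call it *degenerate* if it is trivial on $G_{z,t}\cap G_{w,t}$ for some $w\in\mathscr B$. By F3 and F4, this is equivalent to being trivial on some group $G_{w,t}$ contained in $G_{z,t}$. This is the notion of [MP], stated without the Lie algebra.

**Lemma 1.1.** *Suppose that $G_{z,t+}\subset G_{z',t+}\subset G_{z',t}\subset G_{z,t}$ and that $\chi$ is trivial on $G_{z',t+}$. Then $\chi$ is degenerate if and only if its restriction to $G_{z',t}$ is.*

*Proof.* The first form of the definition passes from $\chi$ to its restriction. The second passes from the restriction to $\chi$. ∎

Let $r\ge t_0$ and let $V$ be a smooth complex representation of $G_k$. Put $V_r=\sum_zV^{G_{z,r+}}$. Let $V'_r$ be the sum of the isotypic subspaces of all nondegenerate characters of level $>r$. Both are subrepresentations. For odd $p$, the equality $V=V_r$ means that $V$ has depth at most $r$.

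**Lemma 1.2.** *We have $V=V_r+V'_r$, and no nondegenerate character of level $>r$ occurs in $V_r$.*

*Proof.* If $\chi$ has level $t>r$ at $z$ and occurs in $V_r$, some $G_{w,r+}$-fixed vector has a nonzero $\chi$-component. Then $\chi$ is trivial on $G_{z,t}\cap G_{w,t}$, so it is degenerate.

Suppose that $Q=V/(V_r+V'_r)$ is nonzero. Since isotypic parts under compact groups are exact, $Q_r=Q'_r=0$. Let $t$ be the infimum of the $u\ge r$ such that some $G_{z,u+}$ fixes a nonzero vector of $Q$. We may take $z\in\mathscr C$, so F3 shows that the infimum is attained. Hence $t>r$, and $Q$ contains a character of level $t$. This character is degenerate, so some $G_{w,t}$ fixes a nonzero vector. By F1, this contradicts the choice of $t$. ∎

## 2. Involutions of the building

**2.1.** Let $\sigma$ be one of our involutions, let $H$ be open in $G^\sigma$, and put $X=G/H$. We use two facts from [Ri, §§2 and 8]: the morphism $\tau:X\to G$ given by $gH\mapsto g\sigma(g)^{-1}$ is finite, and the component group of $G^\sigma$ is a $2$-group. The orbit maps $G\to X$ are smooth, so open subgroups of $G_k$ have open orbits in $X_k$.

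For $x\in X_k$, put
$$s_x=\tau(x)\sigma\in G_k\rtimes\langle\sigma\rangle .$$
Then $s_x^2=1$ and $s_{gx}=gs_xg^{-1}$. Conjugation by $s_x$ is a $k$-involution $\sigma_x$ of $G$, and the stabilizer of $x$ is open in $G^{\sigma_x}$. As an isometry of $\mathscr B$, the element $s_x$ reverses each segment $[z,s_xz]$.

Since $\tau$ is finite and $G_k$ acts properly, for every $c$ the set
$$\{x\in X_k\mid d(z,s_xz)\le c\ \text{ for some }z\in\mathscr C\}\tag{2.1}$$
is relatively compact.

**2.2.** The following statement and F3 give Proposition 0.2.

**Proposition 2.1.** *Let $r\ge t_0$,  $x\in X_k$ and $z\in\mathscr B$. Let $z'$ lie in the first half of $[z,s_xz]$, and assume that $G_{z,r+}\subset G_{z',r+}$. Then $G_{z',r+}x=G_{z,r+}x$.*

*Proof.* Write $s=s_x$, $\theta=\sigma_x$ and $K_w=G_{w,r+}$. The points $z,z',sz',sz$ lie on a segment in this order.

Suppose first that $p$ is odd, and let $g\in K_{z'}$. Applying F4 twice gives
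$$g\theta(g)^{-1}\in K_{z'}K_{sz'}\subset K_zK_{s z'}\subset K_zK_{sz}.$$
Write $g\theta(g)^{-1}=ab$ with $a\in K_z$ and $b\in K_{sz}$. The element
$$y=(a^{-1}g)\,\theta(a^{-1}g)^{-1}=b\,\theta(a)$$
lies in $K_{sz}$ and satisfies $\theta(y)=y^{-1}$. Hence it also lies in $K_z$.

In the pro-$p$-group generated by $y$ there is a square root $v$ of $y$, and $\theta(v)=v^{-1}$. Therefore $h=v^{-1}a^{-1}g$ is fixed by $\theta$. As $h$ belongs to the pro-$p$-group $K_{z'}$, its image in the component group of $G^\theta$ is trivial. So $h$ fixes $x$, and $gx=avx\in K_zx$.

Now suppose that $p=2$. Put $\mathfrak k_w=\mathfrak g_{w,r+}$ and $\mathfrak l=\mathfrak k_{z'}\cap\mathfrak g^\theta$. By F4, each $Y\in\mathfrak k_{z'}$ is a sum $Y_1+Y_2$ with $Y_1\in\mathfrak k_z$ and $Y_2\in\mathfrak k_{z'}\cap\mathfrak k_{sz}$. Then $\theta Y_2\in\mathfrak k_z$, and
$$Y=(Y_1-\theta Y_2)+(Y_2+\theta Y_2)$$
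shows that $\mathfrak k_{z'}=\mathfrak k_z+\mathfrak l$. The group $L=\exp\mathfrak l$ fixes $x$, and
$$[L:L\cap K_z]=[\mathfrak l:\mathfrak l\cap\mathfrak k_z]=[\mathfrak k_{z'}:\mathfrak k_z]=[K_{z'}:K_z].$$
Thus $K_{z'}=K_zL$. ∎

**2.3.** Let $X_1$ and $X_2$ be symmetric spaces attached to $\sigma_1$ and $\sigma_2$, and put $Z=X_{1,k}\times X_{2,k}$. For $x=(x_1,x_2)\in Z$, write $s_i=s_{x_i}$ and
$$\Phi(z,x)=d(z,s_1z)+d(z,s_2z),\qquad \delta(x)=\inf_{z\in\mathscr B}\Phi(z,x).$$
The function $\Phi$ is continuous and convex in $z$, and $\delta$ is $G_k$-invariant. We say that $z$ is *minimal* for $x$ if $\Phi(z,x)=\delta(x)$.

**Lemma 2.2.**

1. *If $g_1,g_2\in G_{z,t_0+}$, then $\Phi(\cdot,(g_1x_1,g_2x_2))$ and $\Phi(\cdot,x)$ agree near $z$. In particular, $z$ is minimal for one of these pairs if and only if it is minimal for the other.*
2. *Every $x$ has a minimal point, and $\delta$ is locally constant.*
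3. *Suppose that $z$ is not minimal for $x$, and choose $i$ with $s_iz\ne z$. Then $\Phi(z',x)<\Phi(z,x)$ for every $z'\ne z$ in the first half of $[z,s_iz]$.*

*Proof.* (1) By F2, the $g_i$ fix a neighbourhood of $z$. A local minimum of a convex function is a global minimum.

(2) Take a minimizing sequence $z_n$, and $g_n\in G_k$ with $g_nz_n\in\mathscr C$. By (2.1), we may assume that $g_nz_n\to z$ and $g_nx\to y$. Then $\Phi(z,y)=\delta(x)$. For large $n$, the pair $g_nx$ lies in the open set $G_{z,t_0+}y_1\times G_{z,t_0+}y_2$. So $\Phi(z,g_nx)=\delta(x)$ by (1), and $g_n^{-1}z$ is minimal for $x$. Local constancy now follows from (1).

(3) Say $i=1$, and put $\epsilon=d(z,z')$. Then
$$d(z',s_1z')=d(z,s_1z)-2\epsilon,\qquad d(z',s_2z')\le d(z,s_2z)+2\epsilon .$$
Suppose that the inequality is an equality. Then $z',z,s_2z,s_2z'$ lie on a segment in this order. Let $m_j$ be the midpoint of $[z,s_jz]$. The segment $I=[m_1,m_2]$ passes through $z$ and has length $\Phi(z,x)/2>0$. Moreover, $I\cup s_jI$ is locally geodesic at $m_j$ for $j=1,2$.

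The images of $I$ under $\langle s_1,s_2\rangle$ therefore form a geodesic line, which $\gamma=s_2s_1$ translates by $\Phi(z,x)$. For any $w\in\mathscr B$ we have $d(w,\gamma w)\le\Phi(w,x)$. Hence, for all $n\ge1$,
$$n\,\Phi(z,x)=d(z,\gamma^nz)\le n\,\Phi(w,x)+2d(z,w).$$
So $z$ is minimal, which is a contradiction. ∎

## 3. Decomposition of the space of coinvariants

**3.1.** Let $R$ be a commutative ring in which $p$ is invertible. Let $\mathscr M$ be the module of $G_k$-coinvariants of $C_c^\infty(Z,R)$, and write $[f]$ for the class of $f$. Since $\delta$ is invariant and locally constant,
$$\mathscr M=\bigoplus_{c\ge 0}\mathscr M(c),$$
where $\mathscr M(c)$ consists of the classes of functions supported on $\delta^{-1}(c)$.

Fix $r\ge t_0$. Let $\mathscr M_r$ be spanned by the classes $[f_1\otimes f_2]$ with $f_1$ fixed by some $G_{z,r+}$. Averaging over this group shows that we may take $f_2$ fixed by it too.

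A *cell at $z$* is the characteristic function of a set $G_{z,r+}x_1\times G_{z,r+}x_2$. Its *height* is $\Phi(z,x)$, and it is *minimal* if $z$ is minimal for $x$. These notions are well defined by Lemma 2.2(1). The cells span $\mathscr M_r$, and a minimal cell of height $c$ has its class in $\mathscr M(c)$.

**Theorem 3.1.** *The module $\mathscr M_r$ is spanned by the classes of minimal cells. Consequently*
$$\mathscr M_r=\bigoplus_c\,\mathscr M_r\cap\mathscr M(c),$$
*and for every $c_0$ the sum of the terms with $c\le c_0$ is a finitely generated $R$-module.*

*Proof.* Write $K_w=G_{w,r+}$. Call a cell *bad* if its class is not in the span of the minimal cells. Suppose that bad cells exist, and let $c$ be the infimum of their heights.

*There is a bad cell of height $c$.* Take bad cells at points $z_n\in\mathscr C$, with heights tending to $c$. By (2.1) and F3, we may pass to a subsequence and assume the following:

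- the points $z_n$ converge to a point $z$;
- the groups $K_{z_n}$ all equal one group $K$, which contains $K_z$ and fixes $z$;
- the cells all equal the characteristic function of one set $Kx_1\times Kx_2$.

By continuity, $\Phi(z,x)=c$. The set $Kx_1\times Kx_2$ is a finite disjoint union of cells at $z$, all of height $c$ because $K$ fixes $z$. One of them is bad.

*This is impossible.* Let $f$ be a bad cell of height $c$, with support $K_zx_1\times K_zx_2$. It is not minimal, and by symmetry we may assume that $s_1z\ne z$. Choose $z'\ne z$ on $[z,s_1z]$, so close to $z$ that F2, F3 and Proposition 2.1 apply. Then $K_{z'}$ contains and normalizes $K_z$, and $K_{z'}x_1=K_zx_1$.

The pro-$p$-group $K_{z'}$ permutes transitively the $K_z$-orbits in $K_{z'}x_2$. So the cell $f'$ at $z'$ with support $K_{z'}x_1\times K_{z'}x_2$ is a sum of $p^j$ translates of $f$, for some $j$. Thus $[f]=p^{-j}[f']$. By Lemma 2.2(3), the height of $f'$ is less than $c$. So $f'$ is not bad, and neither is $f$.

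This proves the first assertion, and the direct sum follows. Finally, (2.1) and F3 show that there are only finitely many cells of height at most $c_0$, up to translation by $G_k$. ∎

**3.2.** From now on $R=\mathbf C$. Let $\mathscr M'_r$ be spanned by the classes $[f_1\otimes f_2]$ with $f_1\in C_c^\infty(X_{1,k})'_r$. By Lemma 1.2, we have $\mathscr M=\mathscr M_r+\mathscr M'_r$.

**Proposition 3.2.** *We have $\mathscr M'_r=\bigoplus_c\mathscr M'_r\cap\mathscr M(c)$.*

*Proof.* Fix $t>r$. A *$t$-cell at $z$* is a nonzero function $f_1\otimes f_2$ with two properties:

- each $f_i$ is supported on a single orbit $G_{z,t}x_i$;
- $f_1$ and $f_2$ transform under $G_{z,t}$ by $\chi$ and $\chi^{-1}$, for a nondegenerate character $\chi$ of level $t$.

Height and minimality are defined as before. Write $e_\chi$ for the projector onto the $\chi$-isotypic part. Since
$$[e_\chi f_1\otimes f_2]=[e_\chi f_1\otimes e_{\chi^{-1}}f_2],\tag{3.1}$$
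the $t$-cells with $t>r$ span $\mathscr M'_r$. It is therefore enough to show that every $t$-cell has its class in the span of the minimal $t$-cells. Suppose not. Define bad $t$-cells accordingly, and let $c$ be the infimum of their heights.

Take bad $t$-cells at points $z_n\in\mathscr C$, with heights tending to $c$. As before, we may assume that $z_n\to z$, and that the groups $G_{z_n,t}$ and $G_{z_n,t+}$, the characters and the supports do not depend on $n$. After scaling, the $t$-cells then equal a single function $f_1\otimes f_2$, with character $\chi_0$ say.

By F3, $f_1$ is a sum of components $e_\chi f_1$, where $\chi$ runs through the characters of level $t$ at $z$ which extend $\chi_0$. These are nondegenerate by Lemma 1.1. By (3.1), $[f_1\otimes f_2]$ is a sum of classes of $t$-cells at $z$ of height $c$. So there is a bad $t$-cell at $z$ of height $c$.

Rename this $t$-cell $f_1\otimes f_2$, with character $\chi$ and support $G_{z,t}x_1\times G_{z,t}x_2$. Say $s_1z\neq z$, and choose $z'\neq z$ close to $z$ on $[z,s_1z]$. The group $G_{z,t}$ fixes $z'$, so $z'$ lies on $[z,s_yz]$ for every $y\in G_{z,t}x_1$. By Proposition 2.1, $G_{z',t+}y=G_{z,t+}y$ for all such $y$. Hence $f_1$ is fixed by $G_{z',t+}$, and $\chi$ is trivial on this group.

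By Lemma 1.1, the restriction of $\chi$ to $G_{z',t}$ is nondegenerate. Cutting the supports into $G_{z',t}$-orbits writes $f_1\otimes f_2$ as a sum of $t$-cells at $z'$. Their height is $\Phi(z',x)$, which is less than $c$ by Lemma 2.2(3). None of them is bad, which is a contradiction. ∎

**3.3.** Let $x_2$ be the origin of $X_2=G/H_2$. Spherical characters on $X_{1,k}$ are now defined using $H_{2,k}$-invariant linear forms.

**Theorem 3.3.** *Let $K$ be a compact open subgroup of $G_k$ and $\Omega$ a compact open subset of $X_{1,k}$.*

1. *The $H_{2,k}$-invariant distributions on $X_{1,k}$ supported in the closure of $H_{2,k}\Omega$ restrict to a finite-dimensional space of linear forms on $C_c^\infty(X_{1,k})^K$.*
2. *The restrictions to $H_{2,k}\Omega$ of the spherical characters of all representations generated by their $K$-fixed vectors span a finite-dimensional space.*

*Proof.* Choose $z$ and $r$ with $G_{z,r+}\subset K$. Choose $c_0$ such that the open and closed invariant set $U=\{y\mid\delta(y,x_2)\le c_0\}$ contains $\Omega$.

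The groups $G_k$ and $H_{2,k}$ are unimodular, and $G_kx_2$ is open and closed in $X_{2,k}$. So an $H_{2,k}$-invariant distribution $T$ defines a linear form on $\mathscr M$ by
$$\tilde T[f_1\otimes f_2]=\int_{G_k/H_{2,k}}f_2(gx_2)\,T(g^{-1}f_1)\,dg .$$
If $f$ is fixed by a compact open subgroup $J$, then
$$\tilde T[f\otimes\mathbf 1_{Jx_2}]=\operatorname{vol}(Jx_2)\,T(f).\tag{3.2}$$

(1) If $T$ is supported in $U$, then $\tilde T$ vanishes on $\mathscr M(c)$ for $c>c_0$. By (3.2), the restriction of $T$ to $K$-fixed functions is determined by the restriction of $\tilde T$ to $\mathscr M_r$. By Theorem 3.1, it is thus determined by the restriction of $\tilde T$ to the finite-dimensional space
$$\mathscr F=\bigoplus_{c\le c_0}\mathscr M_r\cap\mathscr M(c).$$

(2) Let $T=\ell\circ\alpha$ be a spherical character of such a representation $\pi$. Then $\pi=\pi_r$, so $\alpha$ kills $C_c^\infty(X_{1,k})'_r$ by Lemma 1.2. Hence $\tilde T$ kills $\mathscr M'_r$. Theorem 3.1 and Proposition 3.2 give
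$$\bigoplus_{c\le c_0}\mathscr M(c)\subset\mathscr F+\mathscr M'_r .$$
If $f$ is supported in $U$ and fixed by $J$, then $[f\otimes\mathbf 1_{Jx_2}]$ lies in the left-hand side. So $T|_U$ is determined by $\tilde T|_{\mathscr F}$. ∎

Theorem 0.1 is the case $X_1=X_2$.

## 4. The case of large residue characteristic

**4.1.** We return to a single space $X=G/H$, with origin $x_0$. We assume that $k$ has characteristic $0$, and that $p$ is large in terms of $\dim G$ and the ramification index of $k$. In particular, $p$ is odd and $G$ splits over a tamely ramified extension.

The group $H_k$ acts cocompactly on $\mathscr B^\sigma$, which is the building of $H^\circ$ [PY]. Write $\mathfrak g=\mathfrak h\oplus\mathfrak q$ for the eigenspace decomposition under $\sigma$. For $z\in\mathscr B^\sigma$, the lattices split accordingly.

Put $\bar{\mathfrak g}_t=\mathfrak g_{z,t}/\mathfrak g_{z,t+}$. If $\xi\in\mathfrak g_{z,s}\smallsetminus\mathfrak g_{z,s+}$, we call $s$ the *depth* of $\xi$ at $z$, and the image of $\xi$ in $\bar{\mathfrak g}_s$ its *leading term*. We use three standard facts about $G$, valid for large $p$.

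**L1** ([AR, §4]). There is a nondegenerate symmetric form on $\mathfrak g$, invariant under $G$ and $\sigma$, such that
$$\mathfrak g_{z,(-t)+}=\{Y\mid\langle Y,\mathfrak g_{z,t}\rangle\subset\mathfrak p\}.$$
One can take the Killing form on the derived algebra. On the centre, one can take a form coming from a quadratic form on the cocharacter lattice which is invariant under the Galois group and $\sigma$.

**L2** ([DB1, §3.2], [DR, Appendix B]). The exponential is an equivariant homeomorphism from $\bigcup_z\mathfrak g_{z,0+}$ onto $\bigcup_zG_{z,0+}$. It maps $\mathfrak g_{z,t}$ onto $G_{z,t}$ for $t>0$. For $Y\in\mathfrak g_{z,t}$ with $t>0$, $Y'\in\mathfrak g_{z,0+}$ and $\xi\in\mathfrak g_{z,s}$, we have
$$\log(e^Ye^{Y'})\equiv Y+Y' \pmod{\mathfrak g_{z,t+}},\qquad \operatorname{Ad}(e^Y)\xi\equiv\xi+[Y,\xi]\pmod{\mathfrak g_{z,(s+t)+}}.$$

**L3** ([RY, §4], [DB2, §4.2 and Appendix A], [Sl, §7]). Identify $\bar{\mathfrak g}_t$ with $\bar{\mathfrak g}_{t+1}$ by means of $\varpi$. Then $\bar{\mathfrak g}=\bigoplus_{t\in\mathbf R/\mathbf Z}\bar{\mathfrak g}_t$ is a form, over the residue field, of the Lie algebra of a reductive group with the root datum of $G$. This is seen with a Chevalley basis when $G$ is split, and by tame descent in general. The Jacobson–Morozov theory holds in $\bar{\mathfrak g}$:

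- a nonzero nilpotent $e\in\bar{\mathfrak g}_s$ lies in an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\bar{\mathfrak g}_0$ and $f\in\bar{\mathfrak g}_{-s}$;
- $\bar{\mathfrak g}$ is a direct sum of simple modules of dimension $<p$ for this triple;
- the grading by weights comes from a canonical cocharacter of the reductive quotient of the parahoric subgroup at $z$;
- every nilpotent element of $e+\ker\operatorname{ad}f$ other than $e$ has a geometric orbit of larger dimension than that of $e$.

We also note the following. If $\xi$ has depth $s$ at $z$ and lies in $\mathfrak g_{w,s+}$ for some $w\in\mathscr B$, then its leading term at $z$ is nilpotent. Indeed, in an apartment containing $z$ and $w$, that term involves only weights which are positive on $w-z$. We refer to this as $(*)$. It applies in particular to nilpotent $\xi$, whose depth is unbounded on $\mathscr B$.

**Lemma 4.1.** *Let $z\in\mathscr B^\sigma$ and let $e\in\bar{\mathfrak q}_s$ be nilpotent. There are a line $(z_\epsilon)_{\epsilon\in\mathbf R}$ in $\mathscr B^\sigma$ with $z_0=z$, and a $\sigma$-stable grading $\bar{\mathfrak g}_t=\bigoplus_i\bar{\mathfrak g}_t(i)$, with the following properties.*

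1. *We have $e\in\bar{\mathfrak q}_s(2)$, and $\bar{\mathfrak q}_t(i)=[\bar{\mathfrak h}_{t-s}(i-2),e]$ for all $t$ and all $i\ge1$.*
2. *Given $t$, for small $\epsilon>0$ the lattices $\mathfrak q_{z_\epsilon,t+}$ and $\mathfrak q_{z_{-\epsilon},t}$ are the inverse images in $\mathfrak q_{z,t}$ of $\bar{\mathfrak q}_t(>0)$ and $\bar{\mathfrak q}_t(\le0)$ respectively.*
3. *A nilpotent element of $e+\bar{\mathfrak q}_s(\le0)$ is either conjugate to $e$ under the stabilizer of $z$ in $H_k$, or has a geometric orbit of larger dimension in $\bar{\mathfrak g}$.*

*Proof.* For $e=0$, take the constant line and the trivial grading. Otherwise take a triple as in L3; the following adjustment is that of Kostant and Rallis (compare [Po]). The element $(h+\sigma h)/2$ lies in the image of $\operatorname{ad}e$ and acts on $e$ by $2$. By Morozov's lemma, it is the middle term of a unique triple with first term $e$. So we may assume that $h\in\bar{\mathfrak h}_0$ and $f\in\bar{\mathfrak q}_{-s}$.

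The associated cocharacter is then fixed by $\sigma$. Since $p$ is odd, the $\sigma$-fixed subgroup of the parahoric group scheme at $z$ is smooth, so this cocharacter lifts to a cocharacter $\lambda$ of that subgroup over $\mathfrak o$. Thus $\lambda$ is a cocharacter of $H$, and it lies in a maximal split torus of $G$ whose apartment contains $z$. Put $z_\epsilon=z+\epsilon\lambda$, with the sign for which vectors of positive weight gain depth when $\epsilon>0$.

Property (2) follows from §1.2, and (1) from the representation theory of $\mathfrak{sl}_2$. For (3), use the decomposition
$$\bar{\mathfrak q}_s(i)=[\bar{\mathfrak h}_0(i-2),e]\oplus\big(\bar{\mathfrak q}_s(i)\cap\ker\operatorname{ad}f\big)$$
for $i=0,-1,-2,\dots$ in turn. It allows us to conjugate the given element into $e+\ker\operatorname{ad}f$ by elements $\exp Y$, with $Y\in\mathfrak h_{z,0}$ of weight $i-2$. These elements lie in $G_{z_{-\epsilon},0+}$, so they fix $z$. Now apply the last part of L3. ∎

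**4.2.** In what follows, $z$ ranges over $\mathscr B^\sigma$. Put
$$D_t=\sum_zC_c(\mathfrak q/\mathfrak q_{z,t}),\qquad D_{t+}=\sum_zC_c(\mathfrak q/\mathfrak q_{z,t+}).$$
These spaces increase with $t$, and their union is $C_c^\infty(\mathfrak q)$.

A nontrivial coset of $\mathfrak q_{z,t}$ or of $\mathfrak q_{z,t+}$ has a leading term at $z$. We call the coset *nondegenerate* if this term is not nilpotent. We write $T(C)$ for the value of a linear form $T$ on the characteristic function of $C$.

Let $E_t$ be the space of $H_k$-invariant linear forms on $D_t$ which vanish on all nondegenerate cosets of the lattices $\mathfrak q_{z,t}$. Let $J(\mathscr N)$ be the space of $H_k$-invariant distributions on $\mathfrak q$ supported on the nilpotent cone $\mathscr N$.

**Proposition 4.2.** *For every $t\in\mathbf R$, restriction is an isomorphism $J(\mathscr N)\to E_t$.*

*Proof.* Let $T\in E_t$ and $u<t$. Then $T$ is defined on $D_{u+}$, and it vanishes on the nondegenerate cosets of the lattices $\mathfrak q_{z,u+}$.

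*Step 1. If $T(\xi+\mathfrak q_{z,u+})=0$ for all $z$ and all $\xi\in\mathfrak q_{z,u}$, then $T$ vanishes on $D_{u+}$.*

Suppose not. Let $s$ be the supremum of the $s'\le u$ for which there are $z$ and $\xi\in\mathfrak q_{z,s'}$ with $T(\xi+\mathfrak q_{z,u+})\ne0$. Take a sequence $(z_n,\xi_n,s_n)$ of such data with $s_n\to s$. By cocompactness, we may assume that $z_n\to z$. By F3, for large $n$ the set $\xi_n+\mathfrak q_{z_n,u+}$ is a union of cosets of $\mathfrak q_{z,u+}$ contained in $\mathfrak q_{z,s}$.

So the supremum is attained, by some coset $\xi+\mathfrak q_{z,u+}$. By hypothesis $s<u$, and $\xi$ has depth exactly $s$ at $z$. Its leading term $e$ is nilpotent, since $T$ vanishes on nondegenerate cosets.

Apply Lemma 4.1 to $e$. Each $\eta\in\bar{\mathfrak q}_u(>0)$ is the image of $[Y,\xi]$ for some $Y\in\mathfrak h_{z,u-s}$. By L2, $\exp Y$ carries $\xi+\mathfrak q_{z,u+}$ to $\xi+\eta+\mathfrak q_{z,u+}$. Hence, for small $\epsilon>0$,
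$$T(\xi+\mathfrak q_{z_\epsilon,u+})=|\bar{\mathfrak q}_u(>0)|\;T(\xi+\mathfrak q_{z,u+})\ne0 .$$
But $\xi\in\mathfrak q_{z_\epsilon,s+}$, which contradicts the definition of $s$.

*Step 2. If $T$ vanishes on $D_u$, it vanishes on $D_{u+}$.*

Fix $z$. The function $\varphi(\xi)=T(\xi+\mathfrak q_{z,u+})$ on $\bar{\mathfrak q}_u$ is supported on nilpotent elements, and is invariant under the stabilizer of $z$ in $H_k$. Suppose that it is nonzero, and choose $e$ in its support with geometric orbit of maximal dimension. Parts (2) and (3) of Lemma 4.1 give
$$0=T(e+\mathfrak q_{z_{-\epsilon},u})=\sum_{\eta\in\bar{\mathfrak q}_u(\le0)}\varphi(e+\eta)=N\varphi(e)$$
for some integer $N\ge1$. This is absurd. So $\varphi=0$ for every $z$, and Step 1 applies.

*Step 3. For $v<t$, the restriction map $E_t\to E_v$ is injective.*

Let $T$ be in its kernel, and let $u$ be the supremum of the $v'\le t$ such that $T$ vanishes on $D_{v'}$. Since $D_u=\bigcup_{v'<u}D_{v'}$, the form $T$ vanishes on $D_u$.

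Suppose that $u<t$. Then $T$ vanishes on $D_{u+}$ by Step 2. By F3 and cocompactness, there is $u'>u$ such that every lattice $\mathfrak q_{z,u'}$ contains some $\mathfrak q_{w,u+}$. Thus $D_{u'}\subset D_{u+}$, which contradicts the definition of $u$. So $u=t$ and $T=0$.

*Step 4. Conclusion.*

Fix $u<t$. By Steps 1 and 3, an element of $E_t$ is determined by its values on the cosets $\xi+\mathfrak q_{z,u+}$ with $\xi\in\mathfrak q_{z,u}$. These form finitely many $H_k$-orbits, so $E_t$ is finite-dimensional.

Dilation by $\varpi$ gives an isomorphism $E_t\simeq E_{t+1}$. The injective restriction maps $E_{t+n}\to E_t$ are therefore bijective. So $E_t$ is identified with $\varprojlim_nE_{t+n}$, which is the space of invariant distributions vanishing on all nondegenerate cosets.

It remains to see that this space is $J(\mathscr N)$. By $(*)$, nondegenerate cosets do not meet $\mathscr N$. Conversely, let $\xi\in\mathfrak q$ be non-nilpotent. Its depth is bounded above on $\mathscr B^\sigma$, since otherwise $0$ would lie in the closure of its orbit. By F3 and cocompactness, the maximal depth is attained at some point $z$. The leading term of $\xi$ at $z$ is not nilpotent, since otherwise Lemma 4.1 would give a larger depth at $z_\epsilon$. So $\xi$ has a neighbourhood in which all small cosets at $z$ are nondegenerate. ∎

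**4.3.** Put $\mathfrak q_t=\bigcup_z\mathfrak q_{z,t}$ and $\mathfrak q_{t+}=\bigcup_z\mathfrak q_{z,t+}$. For $Y\in\mathfrak q_{0+}$, put $\operatorname{Exp}(Y)=\exp(Y/2)x_0$, so that $\tau(\operatorname{Exp}Y)=\exp Y$.

If $g\in G_{z,t}$ with $t>0$, then $g\sigma(g)^{-1}=\exp Y$ with $Y\in\mathfrak q_{z,t}$. The element $\exp(-Y/2)g$ is then $\sigma$-fixed and lies in a pro-$p$-group, so it belongs to $H_k$. Hence $\operatorname{Exp}$ is an $H_k$-equivariant open embedding which maps $\mathfrak q_{z,t}$ onto $G_{z,t}x_0$.

Fix a character $\psi$ of $k$ which is trivial on $\mathfrak p$ but not on $\mathfrak o$. Define the Fourier transform on $\mathfrak q$ with the kernel $\psi\langle\cdot,\cdot\rangle$.

**Theorem 4.3.**

1. *Every $H_k$-invariant distribution supported in $\mathfrak q_t$ agrees on $D_t$ with a unique element of $J(\mathscr N)$.*
2. *Let $r\ge0$, and let $\Theta$ be a spherical character of a representation of depth at most $r$. There is a unique $T\in J(\mathscr N)$ such that $\Theta\circ\operatorname{Exp}=\hat T$ on $\mathfrak q_{r+}$.*

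*Proof.* (1) By $(*)$, the nondegenerate cosets of the lattices $\mathfrak q_{z,t}$ do not meet $\mathfrak q_t$. So the distribution restricts to an element of $E_t$, and Proposition 4.2 applies.

(2) By L1, the Fourier transform maps $D_{-r}$ onto $C_c^\infty(\mathfrak q_{r+})$. By Proposition 4.2, it is enough to show that the invariant linear form
$$f\mapsto\Theta(\hat f\circ\operatorname{Exp}^{-1})$$
on $D_{-r}$ belongs to $E_{-r}$.

Let $f$ be the characteristic function of a nondegenerate coset $\xi+\mathfrak q_{z,-r}$, where $\xi$ has depth $-u<-r$ at $z$. Up to a constant, $\hat f$ equals $\psi\langle\xi,\cdot\rangle$ on $\mathfrak q_{z,r+}$ and vanishes elsewhere. For $Y_0\in\mathfrak g_{z,u}$ and $Y\in\mathfrak q_{z,r+}$, L2 gives
$$\exp(Y_0)\operatorname{Exp}(Y)\in\operatorname{Exp}(Y+Y_0-\sigma Y_0+\mathfrak q_{z,u+}).$$
So $\hat f\circ\operatorname{Exp}^{-1}$ transforms under $G_{z,u}$ by the character $\chi(\exp Y_0)=\psi(-2\langle\xi,Y_0\rangle)$, which has level $u$.

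If $\chi$ were trivial on some $G_{w,u}\subset G_{z,u}$, then L1 would give $\xi\in\mathfrak g_{w,(-u)+}$. By $(*)$, the leading term of $\xi$ would be nilpotent. So $\chi$ is nondegenerate. By Lemma 1.2, it does not occur in a representation of depth at most $r$. Hence $\Theta$ vanishes on $\hat f\circ\operatorname{Exp}^{-1}$. ∎

Part (2) is Theorem 0.3. Applied to orbital integrals of regular semisimple elements of $\mathfrak q_t$, part (1) gives a range of validity for their germ expansion.

## 5. Examples

**5.1.** Let $G=\mathrm{PGL}_2$ and let $H$ be the diagonal torus. Then $\mathfrak q=k^2$, and $a\in H_k=k^\times$ acts by $(x,y)\mapsto(ax,a^{-1}y)$. There are three nilpotent orbits: the origin and the two punctured axes. Each carries an invariant measure.

The lattices $\mathfrak o\times\mathfrak p$ and $\mathfrak p\times\mathfrak o$ are conjugate, so every invariant distribution satisfies
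$$T(\mathfrak o^\times\times\mathfrak p)=T(\mathfrak p\times\mathfrak o^\times).$$
Thus neither of the measures on the axes extends, by itself, to an element of $J(\mathscr N)$. Their sum does extend, after subtracting the logarithmic divergence at $0$. So $J(\mathscr N)$ has dimension $2$, and the dimension of $E_t$ is not the number of nilpotent orbits.

**5.2.** Let $G=\mathrm{PGL}_2^3$ and let $H$ be the diagonal subgroup. The variety $X$ is spherical but not symmetric. We show that Theorem 0.1(1) fails for it.

We have $X_k=\mathrm{PGL}_2(k)^2$, with $H_k$ acting by simultaneous conjugation. Let $K_0=\mathrm{PGL}_2(\mathfrak o)$, and let $o$ be the vertex of the tree fixed by $K_0$. For $a\ge0$, let $f_a$ be the characteristic function of the set of pairs $(g,h)$ with $d(o,go)=2a$ and $ho=o$. It is invariant under $K_0^3$.

For $n\ge0$, choose an element $t_n$ of an unramified anisotropic torus in $K_0$ whose fixed point set is the ball of radius $n$ around $o$. Put
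$$T_n(f)=\int_{\mathrm{PGL}_2(k)}f(g^{-1}t_0g,\,g^{-1}t_ng)\,dg .$$
These are invariant distributions, supported on closed orbits which meet the compact set $K_0\times K_0$.

Since $d(v,t_0v)=2d(v,o)$ for every vertex $v$, the number $T_n(f_a)$ is proportional to the number of vertices at distance $a$ from $o$ which are fixed by $t_n$. It is nonzero exactly when $a\le n$. So the restrictions of the $T_n$ to $K_0^3$-invariant functions are linearly independent.
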